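\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Regret}{\mathrm{Regret}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Which Norms Admit Online and Bandit Algorithms?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Online Load Balancing and Bandits with Knapsacks have polylogarithmic competitive ratios for $\ell_p$ norms and symmetric norms, but some monotone norms force polynomial ratios. Earlier work gave sufficient conditions for a good ratio. We give a characterization: for every monotone norm on $\R^d$, the best asymptotic ratio is governed by the \emph{UMD constant} $\beta$ of the norm, a classical invariant from the geometry of Banach spaces.

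The optimal ratio equals $\beta$ up to a factor $O(\log d)$ for Bandits with Knapsacks, and up to a factor $O(\log^2 d)$ for load balancing with $d^2$ resources. For Online Generalized Load Balancing and Bandits with Vector Costs, the optimal ratio $R$ satisfies $R=O(\beta\log d)$ and $\beta\le (R\log d)^{O(\log\log d)}$. Moreover, $R=d^{o(1)}$ if and only if $\beta=d^{o(1)}$. The main technical step derives a martingale maximal inequality from an arbitrary load balancing algorithm. Our upper bounds are information-theoretic.
\end{abstract}

\section{Introduction}

A norm is the usual way to turn a vector of loads into one cost. Online load balancing was first understood for $\ell_\infty$ and $\ell_p$ norms~\cite{ANR95,AAFPW97,AAG95}, and bandit problems with budgets followed the same path~\cite{BKS18,ISSS19,KS20}. Kesselheim, Molinaro, and Singla~\cite{KMS23} asked how to handle general monotone norms. They introduced gradient-stable approximations, used them to get $O(\log^2 d)$ ratios for all symmetric norms on $\R^d$, and left arbitrary monotone norms open.

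Two further sufficient conditions have been found since: $p$-supermodularity~\cite{KMS24}, and a martingale maximal inequality for the dual norm~\cite{KMPS26}. Chen, Im, and Sirri~\cite{CIS26} obtained the tight ratio $O(\log d)$ for load balancing with symmetric norms. Their paper also contains an allocation game, for a nested norm on $4^k$ coordinates, whose ratio is at least $(3/2)^k$. So some condition on the norm is needed. However, we know of no converse to these sufficient conditions. When a norm fails them, a different technique might still succeed. This is the question we address:

\begin{center}
\emph{Which property of a monotone norm determines its competitive ratio?}
\end{center}

\subsection{Summary of Our Results}

The answer is a quantity that makes no mention of algorithms, coordinates, or positivity.

\begin{definition}[UMD Constant]
The \emph{unconditional martingale differences} constant $\beta(Y)$ of a normed space $Y$ is the least $\beta$ such that
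\[
\E\Big\|\sum_{t=1}^n \epsilon_t (f_t-f_{t-1})\Big\|^2\le \beta^2\,\E\|f_n-f_0\|^2
\]
for all $Y$-valued martingales $f_0,\dots,f_n$ and all signs $\epsilon_t\in\{\pm1\}$.
\end{definition}

Throughout, $X=(\R^d,\|\cdot\|)$ with $d\ge4$, and the norm is \emph{monotone}: $\|x\|\le\|x'\|$ whenever $|x_i|\le|x'_i|$ for all $i$. We write $\beta=\beta(X)$. It equals $1$ for $\ell_2$, and is at most $\sqrt d$ by John's theorem. We show that $\beta$ bounds the competitive ratio \textbf{from both sides, for every monotone norm}.

As in the bandit literature, our ratios are asymptotic. Each round adds a load in $[0,1]^d$. An algorithm \emph{has ratio $R$} if its expected cost over $T$ rounds is at most $R\cdot\OPT+o(T)$ against every oblivious adversary, or, for maximization, its expected reward is at least $\OPT/R-o(T)$. The $o(T)$ term may depend on the norm and on the number of options per round. Our upper bounds give this term explicitly. Our lower bounds apply in particular to algorithms with no additive term. We place no limit on running time. All constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

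\subsection{Results for Online Algorithms}

\paragraph{Online Generalized Load Balancing.} Each of $T$ jobs arrives with $k$ options, which are load vectors in $[0,1]^d$. The algorithm picks one option at once. It pays the norm of the sum of its picks, and $\OPT$ is the least possible cost in hindsight.

\begin{theorem}[Load Balancing]\label{thm:LB}
For every monotone norm:
\begin{enumerate}
\item There is a deterministic algorithm with cost $O(\beta\log d)\cdot(\OPT+\|\ones\|)$.
\item If some algorithm, possibly randomized, has ratio $R$, then for every integer $i\ge1$,
\begin{equation}\label{eq:converse}
\beta\le (R\log d)^{O(i)}\cdot d^{1/2^i}.
\end{equation}
In particular, $\beta\le(R\log d)^{O(\log\log d)}$.
\end{enumerate}
\end{theorem}

Thus a family of norms admits ratio $d^{o(1)}$ if and only if $\beta=d^{o(1)}$. It admits ratio $\exp(\operatorname{poly}\log\log d)$ if and only if $\beta\le\exp(\operatorname{poly}\log\log d)$. Part 2 holds even for classical unrelated machines (Remark~\ref{rem:unrelated}).

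\paragraph{Several resources.} Suppose now that an option places a load vector on each of $r$ resources, and the cost is the largest of the $r$ norms. This is the generalized form of Online Vector Scheduling to which~\cite{KMS23} reduce that problem. Here the gap is only polylogarithmic.

\begin{theorem}[Several Resources]\label{thm:VS}
For every monotone norm and $r\ge d^2$, the optimal ratio with $r$ resources is $\Omega(\beta/\log^2 d)$ and $O(\beta\log d\log r)$.
\end{theorem}

\subsection{Results for Bandit Algorithms}

\paragraph{Bandits with Knapsacks.} In each round the algorithm plays one of $k$ actions. It then observes that action's reward in $[0,1]$ and load in $[0,1]^d$. One action is null, with no reward and no load. Play stops after the round in which the norm of the total load exceeds a budget $B$. The benchmark $\OPT$ is the best reward of a fixed fractional mixture of actions under the same stopping rule. As in~\cite{KMS23}, the algorithm is told $\OPT$. To define the ratio we take $B\ge\epsilon T$ for an arbitrary fixed $\epsilon>0$, on which the $o(T)$ term may depend.

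For a failure probability $\eta$, let $\Regret=O(\sqrt{Tk\log(Tk/\eta)})$.

\begin{theorem}[Bandits with Knapsacks]\label{thm:BwK}
For every monotone norm and $B\ge C\beta\log d\cdot\|\ones\|$, where $C$ is an absolute constant, there is an algorithm that with probability $1-\eta$ earns
\[
\Omega\Big(\frac{\OPT}{\beta\log d}\Big)-\Big(1+\frac{\OPT\cdot\|\ones\|}{B}\Big)\Regret .
\]
Every algorithm has ratio $\Omega(\beta/\log d)$, even with full feedback.
\end{theorem}

\paragraph{Bandits with Vector Costs.} Here there are no rewards, no budget, and no null action. The goal is to minimize the norm of the total load, and $\OPT$ is the cost of the best fixed mixture.

\begin{theorem}[Bandits with Vector Costs]\label{thm:BwVC}
For every monotone norm there is an algorithm that with probability $1-\eta$ has cost $O(\beta\log d)\cdot(\OPT+\|\ones\|\cdot\Regret)$. The ratio $R$ of any algorithm satisfies~\eqref{eq:converse}.
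\end{theorem}

These theorems transfer results between problems. Any polylogarithmic ratio for load balancing implies a ratio $\exp(O((\log\log d)^2))$ for Bandits with Knapsacks, both for the same norm and for its dual. They also turn facts about UMD spaces into algorithms and lower bounds.

\begin{corollary}\label{cor:families}
For load balancing and both bandit problems, the optimal ratio is:
\begin{enumerate}
\item $O(\kappa\beta(Y)\log d)$ if $X$ embeds linearly in a space $Y$ with distortion $\kappa$. The embedding need not preserve positivity.
\item $O(\log^2 d)$ for the norm $\max_{I\text{ independent}}\sum_{i\in I}|x_i|$ of any loopless matroid.
\item Polylogarithmic for any constant-depth nesting, on disjoint blocks of coordinates, of symmetric norms, matroid norms, and their duals.
\item Polynomial in $d$ for the norm that alternates $\ell_p$ and $\ell_q$ along the levels of a complete binary tree, for any fixed $p\ne q$.
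\end{enumerate}
\end{corollary}

\subsection{Two Martingale Constants and their Key Properties}

Our proofs pass through two constants. Let $\|\cdot\|_*$ be the norm of the dual space $X^*$, and let $K_*=\{y\ge0:\|y\|_*\le1\}$. Maxima and minima of vectors are coordinate-wise.

\begin{definition}[Systems]\label{def:system}
A \emph{system} with $n$ steps consists of a finite probability space, a filtration $\F_1\subseteq\dots\subseteq\F_n$, a random $y\in K_*$, and random vectors $u_1,\dots,u_n\in\R^d_+$, which need not be adapted. Write
\[
\E_t=\E[\,\cdot\mid\F_t],\qquad y_t=\E_t y,\qquad u=\textstyle\sum_t u_t,\qquad s_t=\ip{y_t}{u_t}.
\]
We call $s_t$ the \emph{supply} at step $t$, and $\E\sum_t s_t$ the \emph{value} of the system.
\begin{enumerate}
\item $D_n$ is the supremum of the values of systems with at most $n$ steps and $\|u\|\le1$ always. Put $D=D(X)=\sup_n D_n$.
\item $W=W(X)$ is the least constant such that $\E\sum_t c_t\le W\,\E\|u\|$ for every system and all $\F_t$-measurable \emph{demands} $c_t$ with $0\le c_t\le s_t$ always.
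\end{enumerate}
\end{definition}

Think of $u_t$ as the offline choice at time $t$, and of $y$ as the dual vector that will measure the algorithm's final load. A load $v$ chosen at time $t$ then costs the algorithm $\ip{y_t}{v}$ in expectation.

The constant $D$ is the best constant in a Doob maximal inequality for $X^*$. It is a variant of the ``$C$-goodness'' of Kesselheim, Molinaro, Patton, and Singla~\cite{KMPS26}, who used that inequality and the minimax theorem for fractional load balancing. Our upper bounds adapt their argument to produce non-decreasing prices, which also work with bandit feedback. We show that the optimal ratio for Bandits with Knapsacks is $\Theta(D)$, and that $D$ is essentially $\beta$.

\begin{theorem}\label{thm:DUMD}
$D=O(\beta\log d)$ and $\beta=O(D\log d)$.
\end{theorem}

The constant $W$ is a lower bound on the ratio for load balancing. Our main technical result is that it also controls $D$.

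\begin{theorem}\label{thm:DW}
For every integer $i\ge1$, we have $D\le(W\log d)^{O(i)}\cdot d^{1/2^i}$.
\end{theorem}

\subsection{Constructing Hard Instances from Martingales}

The difficulty in Theorem~\ref{thm:DW} is that the offline solution must process \emph{every} job, so supply must meet demand at every step. In a system of large value, the supply may vanish on all but a $1/\operatorname{poly}(d)$ fraction of the steps, and those steps may be unpredictable. Running $m$ independent copies makes the supply steadier, but in a general norm it can cost a factor $\operatorname{poly}(m)$. We can afford $m=O(\log d)$, which only handles supply that is present with constant probability.

We get many more copies by \textbf{running one system in parallel with itself}. Cut its $n$ steps into about $\sqrt n$ pieces of about $\sqrt n$ steps each. From the start of each piece, draw an independent rerun of that piece. Given the original run, the reruns are independent, so their total supply concentrates when they advance side by side.

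It remains to compare the norms on the reruns with those on the original run. The key observation is that \textbf{this comparison is itself a load balancing problem}. Shown a piece and its rerun, an observer can only guess which is which. Supply placed on either one is therefore present with probability $1/2$, and that is the case we can already handle. Each use of this construction replaces $n$ by $O(\sqrt n)$.

\section{The Maximal Inequality and the UMD Constant}\label{sec:UMD}

Rescaling coordinates changes none of $\beta,D_n,W$. In this section and the next we therefore assume $\|e_i\|=1$ for all $i$. Then $\|\cdot\|$ and $\|\cdot\|_*$ both lie between $\ell_\infty$ and $\ell_1$. In every system, $s_t\le\|u_t\|$ and $\sum_t s_t\le\|u\|_1\le d\|u\|$. Hence
\[
1\le D_n\le\min\{n,d\},\qquad 1\le W\le d .
\]
The value of a system equals $\E\ip{y}{\sum_t\E_t u_t}$. Optimizing over $y$, or instead over the $u_t$, gives
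\begin{equation}\label{eq:forms}
D_n=\sup_{\|u\|\le1}\E\Big\|\sum_{t\le n}\E_t u_t\Big\|=\sup_{y\in K_*}\E\Big\|\max_{t\le n}y_t\Big\|_* ,
\end{equation}
where the suprema also range over filtrations. For the second form, place each coordinate of $u$ at a step where that coordinate of $y_t$ is largest.

\begin{lemma}\label{lem:moment}
In every system, $Z=\|\max_t y_t\|_*$ satisfies $\E Z^2\le 2D\,\E Z\le 2D^2$.
\end{lemma}

\begin{proof}
This is Garsia's argument. Let $Z_t=\|\max_{h\le t}y_h\|_*$ and $Z_0=0$. Applying~\eqref{eq:forms} on each atom of $\F_t$ gives $\E_t[Z-Z_{t-1}]\le\E_t\|\max_{h\ge t}y_h\|_*\le D$. Now take expectations in $Z^2\le2\sum_t(Z_t-Z_{t-1})(Z-Z_{t-1})$.
\end{proof}

We use four standard facts about a finite-dimensional space $Y$; see~\cite[Section 4.2]{HNVW16}.
\begin{itemize}
\item[(F1)] $\beta(Y^*)=\beta(Y)$.
\item[(F2)] $\beta(Y)$ is unchanged if one only allows \emph{dyadic} martingales, whose filtration reveals one fair coin per step.
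\item[(F3)] For $p\ge2$, the inequality defining $\beta(Y)$ holds for $L_p$ norms with constant $O(p\,\beta(Y))$.
\item[(F4)] (Stein's inequality.) For any filtration, any random $f_t\in Y$, and independent uniform signs, $\E\|\sum_t\epsilon_t\E_t f_t\|^2\le\beta(Y)^2\,\E\|\sum_t\epsilon_t f_t\|^2$.
\end{itemize}

\begin{lemma}\label{lem:levels}
$D\le O(\log d)\cdot\min\{\beta,\ D(X^*),\ D_d\}$.
\end{lemma}

\begin{proof}
Fix a system. For $1\le j\le\lceil\log_2 d\rceil$, let $\tau_i^j$ be the first step with $y_{t,i}\ge2^{-j}$. Let $w^j_i$ be the value of $y_{t,i}$ at that step, or $0$ if there is none. Since $y_{t,i}\le1$,
\[
\max_t y_t\le\tfrac1d\ones+2\sum_j w^j .
\]
As $\|\ones\|_*\le d$, it suffices to bound $\E\|w^j\|_*$ by each of the three quantities.

Fix $j$, and let $f_t$ be the restriction of $y$ to the $\F_t$-measurable set $\{i:\tau^j_i=t\}$. Then $w^j=\sum_t\E_t f_t$ and $\sum_t f_t\le y$. So $\E\|w^j\|_*\le D(X^*)$ by the first form in~\eqref{eq:forms}. The $f_t$ have disjoint supports, as do the $\E_t f_t$, so signs do not affect the norms in (F4). Thus $\E\|w^j\|_*\le\beta(X^*)=\beta$. Finally, sort the $d$ times $\min\{\tau^j_i,n\}$ into $\sigma_1\le\dots\le\sigma_d$. These are stopping times, and $w^j\le\max_h\E[y\mid\F_{\sigma_h}]$. Hence $\E\|w^j\|_*\le D_d$.
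\end{proof}

For finite-dimensional spaces $Y_1,\dots,Y_d$, let $X^*(Y_1,\dots,Y_d)$ be their product with the norm $\|(\|f_i\|_{Y_i})_{i\le d}\|_*$.

\begin{lemma}[Composition]\label{lem:comp}
If $\beta(Y_i)\le b$ for all $i$, then $\beta(X^*(Y_1,\dots,Y_d))=O(bD\log d)$.
\end{lemma}

\begin{proof}
Let $f_0=0,f_1,\dots,f_n$ be a dyadic martingale in this space with $\|f_n\|\le1$ always, and let $g=\sum_t\epsilon_t(f_t-f_{t-1})$. By a standard extrapolation (Lemma~\ref{lem:extrap}), it suffices to show $\E\|g\|=O(bD\log d)$.

Put $y=(\|f_{n,i}\|_{Y_i})_i\in K_*$, so that $\|f_{t,i}\|\le y_{t,i}$. For $0\le j\le J=\lceil\log_2 d\rceil$, let $\sigma_{ij}$ be the first $t\ge0$ with $y_{t,i}>2^j/d$, or $n$ if there is none. Put $\sigma_{i,-1}=0$, and note that $\sigma_{iJ}=n$. A non-negative dyadic martingale at most doubles in one step, and $f_0=0$. Hence $\|f_{\sigma_{ij},i}\|\le2^{j+1}/d$.

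Let $g_{ij}$ be the part of $g_i$ coming from the steps $\sigma_{i,j-1}<t\le\sigma_{ij}$. By (F3), its $L_p$ norm is $O(pb\,2^j/d)$. Taking $p=\log_2 d$ shows that
\[
H=\max_{i,j}\frac{\|g_{ij}\|}{2^j/d}
\qquad\text{satisfies}\qquad
(\E H^2)^{1/2}\le(d(J+1))^{1/p}\cdot O(pb)=O(b\log d).
\]
For $j\ge1$, the term $g_{ij}$ vanishes unless $\max_t y_{t,i}>2^{j-1}/d$. Summing over $j$ gives $\|g_i\|\le H(1/d+4\max_t y_{t,i})$. So $\|g\|\le H(1+4\|\max_t y_t\|_*)$. Cauchy--Schwarz and Lemma~\ref{lem:moment} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DUMD}]
The first bound is in Lemma~\ref{lem:levels}. For the second, apply Lemma~\ref{lem:comp} with all $Y_i=\R$, and then (F1).
\end{proof}

\section{Load Balancing Implies a Maximal Inequality}\label{sec:main}

This section proves Theorem~\ref{thm:DW}. We first show that $W$ controls supply that is present with constant probability. We then apply this three times to reduce the number of steps in a general system.

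\subsection{Supply with Constant Probability}

\begin{lemma}\label{lem:dense}
There is $1\le A=O(W\log^3 d)$ with the following property. For every system with $\sum_t\max_\omega\|u_t(\omega)\|\le100d$, and all $\F_t$-measurable $c_t\ge0$,
\[
\E\sum_t\min\{s_t,c_t\}\le\frac18\,\E\sum_t c_t+A\,(1+\E\|u\|).
\]
\end{lemma}

\begin{proof}
On each atom of $\F_t$, let $\tilde c_t$ be the largest number in $[0,c_t]$ with $\Pr(s_t\ge\tilde c_t\mid\F_t)\ge1/8$. Then $\E_t\min\{s_t,c_t\}\le\tilde c_t+c_t/8$. It remains to bound the mean of $C=\sum_t\tilde c_t$. Note that $C\le100d$, because $\tilde c_t\le\max_\omega\|u_t(\omega)\|$.

Assume $C$ is not identically zero, and choose $\lambda>0$ maximizing $\lambda\Pr(C\ge\lambda)$. Let $E$ be the event $C\ge\lambda/2$. The choice of $\lambda$ gives
\begin{equation}\label{eq:weak}
\Pr(C\ge\lambda\mid E)\ge\tfrac12,\qquad \E C\le1+\ln(100d)\cdot\lambda\Pr(C\ge\lambda).
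\end{equation}
For $\tau\in(\lambda/2,\lambda]$, let $t(\tau)$ be the first $t$ with $\tilde c_1+\dots+\tilde c_t\ge\tau$, or $\infty$ if there is none. This is a stopping time. Call $\tau$ \emph{served} if $t=t(\tau)$ is finite and $s_t\ge\tilde c_t$. Then $\Pr(\tau\text{ is served}\mid E)\ge1/16$. Split $(\lambda/2,\lambda]$ into finitely many intervals $I$, on each of which $t(\tau)$ is constant in every outcome. Write $t(I)$ for that value.

Take $m$ independent copies of the system conditioned on $E$, marked by superscripts. We build a new system with one step for each interval, in increasing order. At step $I$, each copy $\ell$ is revealed up to its own time $t^\ell(I)$, and entirely if that time is infinite. The event $\{t(I)=t\}$ lies in $\F_t$ and is contained in $E$. So when $t^\ell(I)=t$, the conditional mean of $y^\ell$ is still $y^\ell_t$.

Fix $y^0\in K_*$ and $w\ge0$ with $\|w\|=\ip{y^0}{w}=1$. The new dual vector is $(y^0+y^1+\dots+y^m)/(m+1)$. If $I$ is served in some copy, take the first such copy $\ell$, let $t=t^\ell(I)$, and set $u_I=(|I|/\tilde c^\ell_t)\,u^\ell_t$. Otherwise set $u_I=|I|\,w$. In both cases the supply at step $I$ is at least $|I|/(m+1)$.

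The intervals with $t^\ell(I)=t$ have total length at most $\tilde c^\ell_t$. So $\sum_I u_I\le\sum_\ell u^\ell+\zeta w$, where $\zeta$ is the total length served in no copy. By independence, $\E\zeta\le\frac\lambda2(15/16)^m$. The definition of $W$ now gives
\[
\frac{\lambda}{2(m+1)}\le W\Big(m\,\frac{\E\|u\|}{\Pr(E)}+\frac\lambda2\Big(\frac{15}{16}\Big)^m\Big).
\]
Choose $m=O(\log d)$ with $d(m+1)(15/16)^m\le1/2$. Since $W\le d$, we get $\lambda\Pr(E)\le4m(m+1)W\,\E\|u\|$. By~\eqref{eq:weak}, the lemma holds with $A=4m(m+1)W\ln(100d)$.
\end{proof}

\subsection{Running a System in Parallel with Itself}

\begin{lemma}\label{lem:sqrt}
For $n\le d$, we have $D_n\le O(A^3)\cdot D_{24\lceil\sqrt n\rceil}$.
\end{lemma}

The proof takes up this subsection. Set
\[
\Delta=D_n,\qquad L=\lceil\sqrt n\rceil,\qquad M=24L,\qquad \delta=\frac{\Delta}{4L}.
\]
Then $ML\le96d$. Take a system with $n$ steps, $\|u\|\le1$, and value greater than $3\Delta/4$.

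We may assume that the system is driven by fair coins. Indeed, its atoms form a tree whose leaves are the outcomes. Moving the transition probabilities to nearby positive dyadic rationals changes the value arbitrarily little, and each transition can then be simulated by a fixed number of coins. So the system is a fixed sequence of \emph{moves}, each either a coin toss or one of the $n$ steps. The $\sigma$-field $\F_t$ is generated by the tosses before step $t$. Write $\E^\sigma$ for the expectation given the tosses up to move $\sigma$.

\paragraph{Cutting into pieces.} We cut the moves into consecutive pieces. The current piece ends with the first move $\sigma$ at which it contains $L$ steps, or
\[
Q=\sum_{t\text{ in the piece so far}}\ip{y_t}{\E^\sigma u_t}>\delta,
\]
or no moves remain. The end $\sigma_j$ of piece $j$ is a stopping time. Pieces after the last move are empty.

By optional stopping, the final values of $Q$, summed over all pieces, have mean equal to the value of the system. So the expected number of non-empty pieces is at most $n/L+\Delta/\delta+1\le6L$. There are more than $M$ of them with probability at most $1/4$. Given the tosses up to $\sigma_M$, the remaining steps form a system of value at most $\Delta$. Hence the steps in the first $M$ pieces contribute a value
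\[
V\ge3\Delta/4-\Delta/4=\Delta/2 .
\]

From now on $j\le M$ and $h\le L$. If the $h$-th step of piece $j$ is step $t$, put
\[
y_{jh}=y_t,\qquad x_{jh}=\E_t u_t,\qquad a_{jh}=\E^{\sigma_j}u_t .
\]
All three are zero if the piece has fewer than $h$ steps. Also put $x_j=\sum_h x_{jh}$, $a_j=\sum_h a_{jh}$, and $\bar y_j=\E^{\sigma_j}y$. Then $\|x_j\|\le L$, $\|a_j\|\le1$, and
\begin{equation}\label{eq:coarse}
V=\E\sum_{j,h}\ip{y_{jh}}{x_{jh}}=\E\sum_j\ip{\bar y_j}{x_j},\qquad \E\Big\|\sum_j a_j\Big\|\le D_M .
\end{equation}
The last inequality is~\eqref{eq:forms} for the $M$ times $\sigma_j$ and the vectors $\sum_{t\text{ in piece }j}u_t$.

The cutting rule has one more consequence.
\begin{itemize}
\item[($\ast$)] Given the tosses before the $h$-th step of piece $j$, either $a_{jh}=x_{jh}$ surely, or $\ip{y_{jh}}{a_{jh}}\le2\delta$ surely.
\end{itemize}
The first case holds if the piece ends with this step. Otherwise this step's term in $Q$ is at most $\delta$ just before the last move of the piece, and one move at most doubles that term.

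\paragraph{Reruns.} Let $\xi_j$ be the string of tosses in piece $j$. Given all the original tosses, draw strings $\xi'_1,\dots,\xi'_M$ independently, where $\xi'_j$ has the law of $\xi_j$ given $\xi_1,\dots,\xi_{j-1}$. We call $\xi'_j$ the \emph{rerun} of piece $j$. Each quantity attached to piece $j$ above is a function of $(\xi_1,\dots,\xi_j)$. A prime denotes the same function at $(\xi_1,\dots,\xi_{j-1},\xi'_j)$. We reveal this enlarged space in two different orders.

\emph{Sequential order.} Let $\G_j$ be generated by $\xi_1,\xi'_1,\dots,\xi_{j-1},\xi'_{j-1}$ and the \emph{unordered} pair $\{\xi_j,\xi'_j\}$. Given $\G_j$, both orders of the pair are equally likely. Given also the order, the later original tosses are fresh fair coins. Therefore
\begin{equation}\label{eq:seq}
\E[y\mid\G_j]=\tfrac12(\bar y_j+\bar y'_j).
\end{equation}

\emph{Parallel order.} Let $\cH_h$ be generated by all the original tosses and, in each rerun, the tosses before its $h$-th step (all its tosses if it has no such step). Given $\cH_h$, the reruns are independent. The vectors $x'_{jh}$ and $y'_{jh}$ are $\cH_h$-measurable, as is the event that rerun $j$ has an $h$-th step. On that event,
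\begin{equation}\label{eq:par}
\E[a'_{jh}\mid\cH_h]=x'_{jh},\qquad \E[\bar y'_j\mid\cH_h]=y'_{jh}.
\end{equation}

Our first claim moves the offline solution to the reruns.

\begin{claim}\label{cl:primal}
$\E\|\sum_j a'_j\|\le6AD_M$.
\end{claim}

\begin{proof}
Choose a random $z\in K_*$ with $\ip{z}{\sum_j(a_j+a'_j)}=\|\sum_j(a_j+a'_j)\|$. Consider the system with filtration $\G_j$, dual vector $z$, and vectors $a_j$. The sum $a_j+a'_j$ is $\G_j$-measurable, so we may use the demands $c_j=\ip{\E[z\mid\G_j]}{a_j+a'_j}$. They satisfy
\[
s_j\le c_j,\qquad \E[s_j\mid\G_j]=c_j/2,\qquad \E\sum_j c_j=\E\Big\|\sum_j(a_j+a'_j)\Big\| .
\]
Lemma~\ref{lem:dense} and~\eqref{eq:coarse} give $(\frac12-\frac18)\,\E\sum_j c_j\le A(1+D_M)\le2AD_M$. The claim follows by monotonicity.
\end{proof}

The second claim moves the dual vector to the reruns. We cap its conditional means by the $y'_{jh}$, so that ($\ast$) will still apply.

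\begin{claim}\label{cl:dual}
There is a random $z\in K_*$ such that, with $\pi_{jh}=\min\{y'_{jh},\,2A\,\E[z\mid\cH_h]\}$,
\[
\Phi:=\E\sum_{j,h}\ip{\pi_{jh}}{x'_{jh}}\ge\tfrac34V-2A .
\]
\end{claim}

\begin{proof}
Take any $\cH_h$-measurable vectors $0\le w_{jh}\le x'_{jh}$, and let $w_j=\sum_h w_{jh}$. Consider the system with filtration $\G_j$, the original dual vector $y$, and vectors $w_j$. It has $M$ steps and $\|w_j\|\le L$, so Lemma~\ref{lem:dense} applies. Use the demands
\[
c_j=\tfrac12\big(\ip{\bar y_j}{x_j}+\ip{\bar y'_j}{x'_j}\big).
\]
They are $\G_j$-measurable, and $\E\sum_j c_j=V$ by~\eqref{eq:coarse}. By~\eqref{eq:seq} and $w_j\le x'_j$, both $s_j$ and $c_j$ are at least $\frac12\ip{\bar y'_j}{w_j}$. By~\eqref{eq:par}, $\E\ip{\bar y'_j}{w_{jh}}=\E\ip{y'_{jh}}{w_{jh}}$. So the lemma gives
\begin{equation}\label{eq:w}
\E\sum_{j,h}\ip{y'_{jh}}{w_{jh}}\le\frac V4+2A\Big(1+\E\Big\|\sum_j w_j\Big\|\Big).
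\end{equation}
For such a family $w$ and a random $z\in K_*$, define
\[
F(w,z)=\E\sum_{j,h}\Big(\ip{y'_{jh}}{x'_{jh}-w_{jh}}+2A\ip{z}{w_{jh}}\Big).
\]
Since $\E\sum_{j,h}\ip{y'_{jh}}{x'_{jh}}=V$, inequality~\eqref{eq:w} says that $\max_z F(w,z)\ge\frac34V-2A$ for every $w$. The function $F$ is affine in each argument, and both range over compact convex sets in finite dimension. By the minimax theorem, some $z$ has $\min_w F(w,z)\ge\frac34V-2A$.

In the term $\ip{z}{w_{jh}}$ we may replace $z$ by $\E[z\mid\cH_h]$. Minimizing separately in each coordinate and on each atom then gives $\min_w F(w,z)=\Phi$.
\end{proof}

The third claim runs the reruns side by side.

\begin{claim}\label{cl:parallel}
$\frac58\Phi\le\frac{\Delta}{8}+2A^2\big(1+\E\|\sum_j a'_j\|\big)$.
\end{claim}

\begin{proof}
Let $S_h=\sum_j\ip{\pi_{jh}}{a'_{jh}}$ and $\mu_h=\E[S_h\mid\cH_h]$. By~\eqref{eq:par}, $\E\sum_h\mu_h=\Phi$. Given $\cH_h$, the terms of $S_h$ are independent. Since $\pi_{jh}\le y'_{jh}$, property ($\ast$) shows that each term is constant or lies in $[0,2\delta]$. So the conditional variance of $S_h$ is at most $2\delta\mu_h$, and
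\[
\E[\min\{S_h,\mu_h\}\mid\cH_h]
=\mu_h-\tfrac12\E\big[|S_h-\mu_h|\bigm|\cH_h\big]
\ge\mu_h-\tfrac12\sqrt{2\delta\mu_h}
\ge\tfrac34\mu_h-\tfrac\delta2 .
\]
Consider the system with filtration $\cH_h$, the dual vector $z$ of Claim~\ref{cl:dual}, and vectors $\sum_j a'_{jh}$. It has $L$ steps, its vectors have norm at most $M$, and its supply at step $h$ is at least $S_h/(2A)$. Lemma~\ref{lem:dense} with demands $\mu_h/(2A)$ gives
\[
\tfrac34\Phi-\tfrac{L\delta}2\le\E\sum_h\min\{S_h,\mu_h\}\le\tfrac18\Phi+2A^2\Big(1+\E\Big\|\sum_j a'_j\Big\|\Big).
\]
Finally, $L\delta/2=\Delta/8$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sqrt}]
The three claims and $V\ge\Delta/2$ give
\[
\tfrac58\big(\tfrac38\Delta-2A\big)\le\tfrac18\Delta+2A^2(1+6AD_M).
\]
Since $\frac{15}{64}>\frac18$, we get $\Delta=O(A^3D_M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DW}]
We may assume $d\ge48^2$, since $D\le d$. Lemma~\ref{lem:sqrt} replaces $n$ by at most $48\sqrt n$, which stays at most $d$. Starting from $n=d$, after $i$ applications at most $48^2d^{1/2^i}$ steps remain. Using $D_n\le n$ and Lemma~\ref{lem:levels},
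\[
D\le O(\log d)\cdot D_d\le O(\log d)\cdot\big(O(W\log^3 d)\big)^{3i}\cdot d^{1/2^i}.\qedhere
\]
\end{proof}

\section{The Maximal Inequality Implies Monotone Prices}

All our algorithms use one pricing rule. Its prices play the role that gradients of the smoothed norm play in~\cite{KMS23}, but they may depend on the order in which load arrived. We no longer normalize the coordinates.

\begin{lemma}[Monotone Prices]\label{lem:prices}
For every $b\ge18D\|\ones\|$ there is a deterministic rule that, given loads $v_1,\dots,v_{t-1}\in[0,1]^d$, posts a price vector $p_t\ge0$ such that:
\begin{enumerate}
\item $p_1\le p_2\le\cdots$, and $\|p_t\|_*\le2D$ for all $t$.
\item If $\|v_1+\dots+v_t\|\ge b$, then $\sum_{h\le t}\ip{p_h}{v_h}\ge b/4$.
\end{enumerate}
In particular, any vectors $v^*_t\ge0$ satisfy $\sum_t\ip{p_t}{v^*_t}\le2D\|\sum_t v^*_t\|$.
\end{lemma}

\begin{proof}
Let $b'=b-\|\ones\|$. Call a word $i_1\cdots i_m$ over $[d]$ \emph{complete} if $\|e_{i_1}+\dots+e_{i_m}\|\ge b'$ and no proper prefix has this property. There are finitely many complete words. A \emph{table} $\pi$ assigns a vector in $2D\cdot K_*$ to each non-empty prefix of a complete word, and is non-decreasing along each word. Its \emph{revenue} on a word is $\sum_h\pi(i_1\cdots i_h)_{i_h}$. Tables form a compact convex set, and revenue is linear in the table.

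Fix a distribution on complete words. Let $\F_h$ reveal the first $h$ letters. Choose $y\in K_*$, depending on the word, with $\sum_h y_{i_h}\ge b'$. Call $h$ \emph{good} if $\|\max_{g\le h}\E_g y\|_*\le2D$. Give the prefix of length $h$ the maximum of $\E_g y$ over good $g\le h$. A prefix of probability zero inherits its parent's vector, with $0$ at the root. This defines a table. Goodness of $h$ is $\F_h$-measurable, so the expected revenue is at least
\[
\E\sum_{h\text{ good}}(\E_h y)_{i_h}=\E\sum_{h\text{ good}}y_{i_h}\ge b'\Pr(\text{every $h$ is good})\ge b'/2,
\]
by~\eqref{eq:forms} and Markov's inequality. By the minimax theorem, a single table $\pi$ has revenue at least $b'/2$ on every complete word.

The rule maintains a word, initially empty. After each round it appends, one at a time, the coordinates $i$ whose total load has reached a new integer. It stops appending once the word is complete. It posts $\pi$ of the current word, or $0$ if the word is empty. Property 1 is immediate.

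If the total load has norm at least $b$, its integer part has norm at least $b'$, so the word is complete. Suppose $i$ occurs $m$ times, with revenues $a_1\le\dots\le a_m$. Each round adds at most $1$ to coordinate $i$. So for $\ell\le m-2$, the load on $i$ between levels $\ell+1$ and $\ell+2$ arrived after the $\ell$-th occurrence was appended, and it paid at least $a_\ell$. We thus lose at most $2a_m$ on coordinate $i$, and at most $4D\|\ones\|$ in total. The payments are at least $b'/2-4D\|\ones\|\ge b/4$.
\end{proof}

\section{Applications to Online Algorithms}

\subsection{The Algorithm}

\begin{proposition}\label{prop:alg}
With $r\ge1$ resources, there is a deterministic algorithm of cost $O(D\log(2r))\cdot(\OPT+\|\ones\|)$.
\end{proposition}

\begin{proof}
We combine the prices with exponential weights, as in~\cite{AAFPW97}. The algorithm works in stages. It starts with $b=18D\|\ones\|$ and doubles $b$ after each stage.

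In a stage, each resource $\ell$ has a counter $n_\ell$, initially $0$, and runs a fresh copy of the pricing rule. When the load in its current run reaches norm $b$, it increments $n_\ell$ and starts a new run. Each job takes the option $(v^1,\dots,v^r)$ minimizing $\sum_\ell2^{n_\ell}\ip{p^\ell}{v^\ell}$, where $p^\ell$ is the current price on resource $\ell$. The stage ends when $S=\sum_\ell2^{n_\ell}$ exceeds $2r$.

Consider a stage that ends. By Lemma~\ref{lem:prices}, the algorithm's weighted payments are at least $\frac b4\sum_\ell(2^{n_\ell}-1)\ge bS/8$. At the same prices, the optimal options would pay at most $2D\cdot\OPT\cdot\sum_\ell2^{n_\ell+1}=4DS\cdot\OPT$. The algorithm picks the cheapest option, so $b\le32D\cdot\OPT$. Hence the last stage has $b=O(D)\cdot(\OPT+\|\ones\|)$.

In one stage, a resource receives load in at most $1+\log_2(2r)$ runs, each of norm at most $b+\|\ones\|$. Summing over the stages gives the bound.
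\end{proof}

\subsection{The Lower Bounds}

\begin{proposition}\label{prop:lower}
Every algorithm for Online Generalized Load Balancing or Bandits with Vector Costs has ratio at least $W$.
\end{proposition}

\begin{proof}
Take a system with $\F_t$-measurable demands $0\le c_t\le s_t$. Scale the $u_t$ and $c_t$ together so that $u_t\in[0,1]^d$. The adversary draws an outcome $\omega$ and presents each step $N$ times. Options are indexed by the outcomes $\omega'$. At step $t$, option $\omega'$ has load $u_t(\omega')$ if $\omega'$ lies in the same atom of $\F_t$ as $\omega$. The other options copy the first option of that atom.

Every option $v$ at step $t$ has $\ip{y_t}{v}\ge c_t$. The algorithm's choice $v$ depends only on $\F_t$ and on independent coins, so $\E\ip{y}{v}=\E\ip{y_t}{v}$. Its expected cost is therefore at least $N\,\E\sum_t c_t$. Always choosing option $\omega$ costs $N\|u\|$. If the algorithm has ratio $R$, letting $N\to\infty$ gives $\E\sum_t c_t\le R\,\E\|u\|$.
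\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LB}]
Part 1 follows from Proposition~\ref{prop:alg} and Theorem~\ref{thm:DUMD}. Part 2 follows from Proposition~\ref{prop:lower} and Theorems~\ref{thm:DUMD} and~\ref{thm:DW}.
\end{proof}

\begin{remark}\label{rem:unrelated}
Proposition~\ref{prop:lower} also holds for unrelated machines. Mix $y$ with a fixed positive vector of $K_*$, at an arbitrarily small loss in the demands, so that all $y_{t,i}>0$. Give the jobs of step $t$ size $c_t/y_{t,i}$ on machine $i$, after scaling so that all sizes are at most $1$. The algorithm's cost is bounded below as before. Offline, send a fraction $y_{t,i}u_{t,i}/s_t$ of these jobs to machine $i$, skipping steps with $c_t=0$. This adds load at most $Nu_t$, up to a rounding error independent of $N$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:VS}]
The upper bound follows from Proposition~\ref{prop:alg}. For the lower bound, note that the problem is load balancing in the space $\hat X=\R^{dr}$ with norm $\max_\ell\|x^\ell\|$. Its dual norm is $\sum_\ell\|y^\ell\|_*$.

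Take $r$ independent copies of a system in $X$ with $d$ steps, $\|u\|\le1$, and value at least $D_d/2$. Put one copy on each resource, and use the dual vector $\hat y=(y^1,\dots,y^r)/r$. The supply $s_t$ is now an average of $r$ conditionally independent variables in $[0,1]$. So $c_t=\E_t s_t$ satisfies $\E(c_t-s_t)_+\le1/\sqrt r\le1/d$.

Fix non-negative unit vectors $w\in\hat X$ and $y^0\in\hat X^*$ with $\ip{y^0}{w}=1$. Replace $\hat y$ by $(\hat y+y^0)/2$, and add $(c_t-s_t)_+\,w$ to the vector of step $t$. The supply is now at least $c_t/2$ always, and the sum of the vectors has expected norm at most $2$. Thus $W(\hat X)\ge D_d/8$. By Lemma~\ref{lem:levels} and Theorem~\ref{thm:DUMD}, this is $\Omega(\beta/\log^2 d)$. Now apply Proposition~\ref{prop:lower} to $\hat X$.
\end{proof}

\section{Applications to Bandit Algorithms}

As in~\cite{ISSS19,KS20,KMS23}, we feed scalar surrogate payoffs to \textsc{Exp3.P}~\cite{ACFS02}. Suppose the payoffs lie in $[-\rho,\rho]$ and are chosen by an adaptive adversary. Then with probability $1-\eta$, the regret is at most $\rho\cdot\Regret$ on every prefix of each of up to $T$ restarts. This follows from the fixed-horizon guarantee by zeroing the payoffs after the prefix and taking a union bound. The pricing rule uses only the algorithm's own past loads, so bandit feedback is enough to run it.

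\subsection{Bandits with Knapsacks}

We show that the optimal ratio is $\Theta(D)$. The two arguments below, together with Theorem~\ref{thm:DUMD}, prove Theorem~\ref{thm:BwK}.

\paragraph{The algorithm.} Assume $B\ge18D\|\ones\|$. Run the pricing rule with $b=B$, and let $\lambda=\OPT/(8DB)$. An action with reward $g$ and load $v$ has surrogate payoff $g-\lambda\ip{p_t}{v}$. So we may take $\rho=1+\OPT\cdot\|\ones\|/B$.

Suppose the algorithm exhausts its budget. Compare it with the null action up to that round. By Lemma~\ref{lem:prices}, its reward is at least
\[
\lambda B/4-\rho\cdot\Regret=\OPT/(32D)-\rho\cdot\Regret .
\]
Otherwise, compare it with a mixture of reward at least $\frac34\OPT$, up to the round where that mixture stops. The mixture's load has norm at most $B+\|\ones\|\le2B$, so it pays at most $4DB$ at the posted prices. The algorithm's reward is then at least
\[
\tfrac34\OPT-4\lambda DB-\rho\cdot\Regret=\OPT/4-\rho\cdot\Regret .
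\]

\paragraph{The lower bound.} By~\eqref{eq:forms}, there is a system with $\|u\|\le1$ in which $Z=\|\max_t y_t\|_*$ equals $\sum_t s_t$ and has mean at least $D/2$. Lemma~\ref{lem:moment} and the Paley--Zygmund inequality give $\Pr(Z\ge D/4)\ge1/16$.

Choose $\theta\in(0,1]$ with all $\theta u_t\in[0,1]^d$. Draw an outcome $\omega$, present each step $N$ times, and set $B=\theta N$. Besides the null action, there is one action for each outcome $\omega'$. At step $t$ it has load $v=\theta u_t(\omega')$ and reward $\ip{y_t(\omega)}{v}\in[0,1]$. If $\Lambda$ is an algorithm's total load, its expected reward is $\E\ip{y}{\Lambda}\le B+\|\ones\|$, even with full feedback. The action $\omega$ stays within budget and earns $BZ$.

We must still tell the algorithm $\OPT$ without revealing $\omega$. Let $V=BD/4$. In the first round where the benchmark for the rewards so far would exceed $V$, scale that round's rewards down so that it equals $V$, and set all later rewards to zero. The benchmark is continuous in the scaling factor, so this is possible. The change uses no future information and only lowers rewards, so the bound $B+\|\ones\|$ still holds.

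Now always give the algorithm the input $V$. With probability at least $1/16$, this is the true value of $\OPT$. An algorithm with ratio $R$ must therefore satisfy $\frac1{16}(V/R-o(N))\le B+\|\ones\|$. Letting $N\to\infty$ gives $R\ge D/64$. \qed

\subsection{Bandits with Vector Costs}

\begin{proof}[Proof of Theorem~\ref{thm:BwVC}]
Work in stages, starting with $b=18D\|\ones\|$ and doubling $b$ after each stage. A stage restarts the pricing rule and \textsc{Exp3.P}, uses the surrogate cost $\ip{p_t}{v}\in[0,2D\|\ones\|]$, and ends when its load reaches norm $b$. For a stage that ends, Lemma~\ref{lem:prices} gives
\[
b/4\le2D\cdot\OPT+2D\|\ones\|\cdot\Regret .
\]
Each stage adds load of norm at most $2b$, so the total cost is $O(D)\cdot(\OPT+\|\ones\|\cdot\Regret)$. Theorem~\ref{thm:DUMD} gives the stated bound. The converse follows from Proposition~\ref{prop:lower}, as for Theorem~\ref{thm:LB}.
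\end{proof}

\section{Conclusions and Further Directions}

The UMD constant tells us, norm by norm, how well these online and bandit problems can be solved. Three questions remain.

First, our converse for load balancing and Bandits with Vector Costs has $\log\log d$ in the exponent. We do not know whether $\beta\le(R\log d)^{O(1)}$. That bound would identify exactly the norms with polylogarithmic ratio, as Theorems~\ref{thm:VS} and~\ref{thm:BwK} do for their problems. Second, our price table has exponential size, and it would be valuable to compute comparable prices efficiently from an oracle for the norm. Third, ratios with no additive term are not determined by $\beta$ (Appendix~\ref{sec:related}), and a characterization for jobs of unbounded size is open.

\appendix
\section{Further Related Work and Missing Proofs}

\subsection{Further Related Work}\label{sec:related}

\paragraph{UMD spaces.} Bourgain~\cite{Bou84} and Rubio de Francia~\cite{RdF86} proved that a Banach function space is UMD exactly when the lattice maximal operator is bounded for both the space and its dual. Theorem~\ref{thm:DUMD} is a finite-dimensional counterpart with linear dependence, in which one side suffices. Qiu~\cite{Qiu12} studied a constant close to the first form in~\eqref{eq:forms}. He bounded it by applying Stein's inequality to disjoint vectors, as we do in Lemma~\ref{lem:levels}. The reruns in Section~\ref{sec:main} form a decoupled tangent sequence, a standard construction~\cite{dlPG99}.

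\paragraph{Online learning.} Banach space invariants already characterize some kinds of regret. Martingale type governs online convex optimization~\cite{SST11}, and the UMD property governs regret bounds that adapt to empirical Rademacher complexity~\cite{FRS17}. Those results concern additive regret against a fixed decision.

\paragraph{Gradient stability.} A small UMD constant is a much weaker requirement than gradient stability. Consider $\|x\|=\sum_{i\le m}\max_{t\le m}|x_{it}|$, with $d=m^2$. Its UMD constant is polylogarithmic, by the proof of Corollary~\ref{cor:families}. Against a deterministic algorithm, let job $t$ offer $e_{it}$ for each row $i$ that the algorithm has not used. After $m$ jobs the algorithm has cost $m$, while its last row gives $\OPT=1$. So the additive term in Theorem~\ref{thm:LB} cannot be dropped. By~\cite{KMS23}, a $\frac14$-gradient-stable approximation with error $(\alpha,\gamma)$ gives a deterministic $O(\alpha+\gamma)$ ratio with no additive term. Hence $\alpha+\gamma=\Omega(\sqrt d)$ for this norm.

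\subsection{Extrapolation from Bounded Martingales}

The following is Burkholder's good-$\lambda$ argument, included to track the constant.

\begin{lemma}\label{lem:extrap}
Let $\Gamma\ge1$. Suppose $\E\|\sum_t\epsilon_t(f_t-f_{t-1})\|\le\Gamma$ for all signs and all dyadic $Y$-valued martingales with $f_0=0$ and $\|f_n\|\le1$. Then $\beta(Y)=O(\Gamma)$.
\end{lemma}

\begin{proof}
By (F2), it suffices to consider a dyadic martingale $f$ with $f_0=0$. Let $g_t=\sum_{h\le t}\epsilon_h(f_h-f_{h-1})$, and put $f^*=\max_t\|f_t\|$ and $g^*=\max_t\|g_t\|$. Fix $\lambda>0$ and $\delta=1/(64\Gamma)$. Let $\mu$ be the first $t$ with $\|g_t\|>\lambda$. Let $\nu$ be the first $t$ with $\|f_t\|>\delta\lambda$ or $\|f_{t+1}-f_t\|>2\delta\lambda$. This is a stopping time, because the norm of a dyadic increment is known one step ahead.

The increments of $f$ at times $\mu<t\le\nu$ form a martingale of norm at most $4\delta\lambda$. If $g^*>2\lambda$ and $f^*\le\delta\lambda$, then $\nu=\infty$ and $\|g_\mu\|\le3\lambda/2$. So the signed version of that martingale exceeds $\lambda/2$ in norm at some time. Given the past at $\mu$, the hypothesis and Doob's inequality bound the probability of this by $8\delta\Gamma=1/8$. Thus
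\[
\Pr(g^*>2\lambda)\le\tfrac18\Pr(g^*>\lambda)+\Pr(f^*>\delta\lambda).
\]
Integrating against $2\lambda\,d\lambda$ and using Doob's $L_2$ inequality gives $\E(g^*)^2\le8\delta^{-2}\,\E(f^*)^2\le32\delta^{-2}\,\E\|f_n\|^2$.
\end{proof}

\subsection{Families of Norms}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
Part 1 holds because $\beta(X)\le\kappa\beta(Y)$, directly from the definition.

For parts 2 and 3 we use the following result of~\cite{KMPS26}. If $(f_t)$ is a $[0,1]^d$-valued martingale with $\|f_n\|\le1$, and $\epsilon\in(0,1]$, then $\E\|(\max_t f_t-\epsilon\ones)_+\|\le C\ln(1/\epsilon)$. Here $C=1$ for Lov\'asz extension norms, which include matroid norms, and $C=O(\log d)$ for symmetric norms. Scale so that $\|e_i\|=1$ and take $\epsilon=1/d$. By~\eqref{eq:forms}, $D(X^*)\le1+C\ln d$.

For matroid norms, Lemma~\ref{lem:levels} now gives $D(X)=O(\log^2 d)$. Our three algorithms have ratio $O(D)$, which proves part 2. By Theorem~\ref{thm:DUMD} and (F1), matroid norms, symmetric norms, and their duals have polylogarithmic UMD constants. Lemma~\ref{lem:comp}, applied with $X^*$ in place of $X$, gives
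\[
\beta(X(Y_1,\dots,Y_d))\le O(\log^2 d)\cdot\beta(X)\cdot\max_i\beta(Y_i).
\]
Induction on the depth proves part 3.

For part 4, Qiu~\cite{Qiu12} proved that the alternating norm on $d=4^k$ coordinates has $\beta\ge c^k$, where $c=c(p,q)>1$. So $\beta\ge d^\gamma$ for a fixed $\gamma>0$. Apply Theorem~\ref{thm:BwK}, and apply~\eqref{eq:converse} with a fixed $i$ such that $2^{-i}\le\gamma/2$.
\end{proof}

\end{document}
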